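# The minimax risk of multivariate convex regression for arbitrary design points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax risk of convex regression for every set of $n$ design points in $\mathbb R^d$, up to a factor $d$ and logarithmic factors. It is the largest value, over convex functions, of the sum of the squared local moduli of continuity at the design points. It is also the worst-case oracle risk of approximation by maxima of affine functions. We construct an estimator, computed with $O(n^3\log n)$ linear programs, that attains this risk within a factor $Cd^4\log^8(en)$ for every design. The estimator is also locally minimax at every convex function, up to such factors, and it comes with an honest confidence band. Under random design with an unknown bounded density on any convex body, the same construction attains the minimax risk of that distribution up to logarithmic factors. For product grids in dimension $d\ge2$, we show that the worst-case rate is $n^{-1/d}$.

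## 1. Introduction

Let $n\ge2$ and consider the model
$$
y=\mu+\xi,\qquad \xi\sim\mathcal N(0,\sigma^2I_{n\times n}),
$$
where $\mu\in\mathbb R^n$ is unknown and $\sigma>0$ is known. The minimax risk of a set $K\subset\mathbb R^n$ is
$$
\mathfrak R(K)=\inf_{\tilde\mu}\sup_{\mu\in K}\mathbb E_\mu|\tilde\mu-\mu|_2^2 ,
$$
where estimators may be randomized. Rates quoted below refer to the risk divided by $n$. Given design points $x_1,\dots,x_n\in\mathbb R^d$ and $V>0$, put
$$
\mathcal K=\{(f(x_1),\dots,f(x_n))^T:\ f:\mathbb R^d\to\mathbb R\text{ convex}\},\qquad \mathcal K(V)=\mathcal K\cap[0,V]^n .
$$
We ask how $\mathfrak R(\mathcal K(V))$ depends on the design, and whether it can be attained efficiently.

### 1.1. Univariate convex regression

For equispaced points on the line, the rate is $n^{-4/5}$ [11]. Bellec [2] found that it can be as slow as $n^{-2/3}$ for other designs, and that this is the worst case. He also proved that, for any design on the line, the Least Squares (LS) estimator over $\mathcal K$ satisfies
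$$
\mathbb E_\mu|\hat\mu^{\rm LS}-\mu|_2^2\le\min_{u\in\mathcal K}\big(|u-\mu|_2^2+8\sigma^2q(u)\log(en)\big).\tag{1.1}
$$
Here and in every dimension, $q(u)$ is the least number of affine functions whose maximum equals $u$ on the design.

### 1.2. Multivariate convex regression

For $d\ge2$ the design matters much more. With bounded convex functions and uniform random design, the rate is $n^{-4/(d+4)}$ on a polytope and $n^{-2/(d+1)}$ on a ball [12, 10]. If the points are in convex position, no estimator is consistent.

Least Squares is not optimal in general. For $d\ge5$, its rate on polytopes is $n^{-2/d}$ up to logarithms [15]. Kur and Putterman [16] gave the first nearly optimal estimator with polynomial running time. It runs in time $n^{O(d)}$ and requires a random design with a known density bounded above and below. For bounded functions it also requires a polytopal domain. Confidence bands were constructed in [9] for $d=1$, and in [6] for the multivariate white noise model.

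For a general convex set, the minimax risk is a fixed point of the local entropy [19]. This does not identify the relevant features of a design, and the associated estimator searches over packing sets. Efficient procedures are known for some symmetric sets; see for instance [20].

### 1.3. Local moduli and the main result

For a closed convex set $K$, a point $\theta\in K$ and $\rho\ge0$, define
$$
\omega_i^{\pm}(\theta,\rho)=\max\{\pm(v_i-\theta_i):\ v\in K,\ |v-\theta|_2\le\rho\},\qquad \omega=\omega^++\omega^-\in\mathbb R^n .
$$
We write $\omega_K$ when the set needs to be named. Such local moduli were used in [4] for inference on a univariate convex function at one point. Let
$$
\Gamma(K)=\sup_{\theta\in K}\ \sum_{i=1}^n\omega_i^+(\theta,\sigma)^2 .
$$
For $K=\mathcal K(V)$, the upper modulus is the height of a cap:
$$
\omega_i^+(\theta,\sigma)=\max\Big\{\ell(x_i)-\theta_i:\ \ell\text{ affine},\ \max_j\ell(x_j)\le V,\ \sum_j(\ell(x_j)-\theta_j)_+^2\le\sigma^2\Big\}.\tag{1.2}
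$$
Indeed, the maximum of $\theta$ and such an $\ell$ lies in $K$. Conversely, any $v\in K$ has a supporting affine function at $x_i$. Finally, in analogy with (1.1), let
$$
\mathfrak A(V)=\sup_{\mu\in\mathcal K(V)}\ \inf_{u\in\mathcal K}\big(|u-\mu|_2^2+\sigma^2q(u)\big).
$$
The letters $c,C,C'$ denote positive absolute constants, unless stated otherwise.

**Theorem 1.1.** *Let $d\ge1$ and let $x_1,\dots,x_n\in\mathbb R^d$ be arbitrary.*

*(i) For all $V\ge\sigma$,*
$$
\frac{c\,\Gamma(\mathcal K(V))}{\log^2(en)}\le\mathfrak R(\mathcal K(V))\le Cd\log(en)\,\mathfrak A(V)\le C'd\log(en)\log\Big(\frac{enV}{\sigma}\Big)\Gamma(\mathcal K(V)).
$$

*(ii) There is an estimator $\hat\mu\in\mathcal K$, which does not depend on $V$, such that for all $V\ge\sigma$,*
$$
\sup_{\mu\in\mathcal K(V)}\mathbb E_\mu|\hat\mu-\mu|_2^2\le Cd^4\log^8(en)\ \mathfrak R(\mathcal K(V)).
$$
*It is computed with $O(n^3\log n)$ linear programs and at most one quadratic program, each with $n(d+1)$ variables and $O(n^2)$ constraints.*

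The benchmark in (ii) is the minimax risk of the given design. Depending on that design, the rate ranges from $1/n$ to a constant.

In the definition of $\Gamma$, a single $\theta$ serves all coordinates. Estimating each coordinate at its own minimax rate would put the supremum inside the sum. That already gives the wrong rate, $n^{-2/3}$, for equispaced points on the line.

### 1.4. Organisation of the paper

- *Confidence bands.* Section 2 constructs a band for an arbitrary closed convex set, with width governed by $\omega$.
- *Lower bounds.* Section 3 shows that $\omega$ also bounds the minimax risk from below, for convex functions and a wider family of constraints.
- *Arbitrary design points.* Section 4 proves local minimaxity and Theorem 1.1, and treats product grids.
- *Random design.* Section 5 treats the integrated squared loss.

Two proofs are deferred to Appendices A and B.

### 1.5. Preliminary properties

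Inequalities, maxima $\vee$ and minima $\wedge$ of vectors are coordinatewise. We write $[L,U]$ for a box, $B(\theta,r)$ for a closed Euclidean ball, $e_i$ for the basis vectors, $\mathbf 1_S$ for the indicator of $S$, and $H_n=\sum_{k\le n}1/k$.

The moduli increase with $K$. They are concave in $\rho$ and at most $\rho$, hence continuous in $\rho$. For $\mu,\theta\in K$ and $\lambda\ge1$, shrinking $K$ towards $\mu$ gives
$$
\omega^\pm(\theta,\lambda\rho)\le\lambda\,\omega^\pm\big(\mu+(\theta-\mu)/\lambda,\ \rho\big).\tag{1.3}
$$
In particular, $\omega^\pm(\theta,\lambda\rho)\le\lambda\omega^\pm(\theta,\rho)$.

We use two standard facts. First, if $\mathrm{KL}(\mathbb Q,\mathbb Q')\le1$, then $\int\min(d\mathbb Q,d\mathbb Q')\ge1/(2e)$ [23, Lemma 2.6]. Hence, for any statistic $Z$ and real numbers $t,t'$,
$$
\mathbb E_{\mathbb Q}(Z-t)^2+\mathbb E_{\mathbb Q'}(Z-t')^2\ge(t-t')^2/(4e).\tag{1.4}
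$$
It follows that $\mathfrak R(K)\ge c\min(\sigma,\operatorname{diam}K)^2$ for convex $K$.

Second, take finitely many linear subspaces $S_m$ and weights $\gamma_m$ with $\sum_m e^{-\gamma_m}\le1$. By [3], some estimator has risk at most
$$
C\min_m\big(\operatorname{dist}(\mu,S_m)^2+\sigma^2(\dim S_m+\gamma_m+1)\big)\qquad\text{for all }\mu\in\mathbb R^n.\tag{1.5}
$$

## 2. A general tool: confidence bands for closed convex sets

In this section, $K$ is any nonempty closed convex set. The duality between moduli and affine estimators of one linear functional goes back to Donoho [8]; see [14] for its computational form. We apply it to all coordinates at once, with weights equal to the current widths of the band, and then iterate.

### 2.1. One refinement step

Let $[L,U]$ be a bounded box such that $Q=K\cap[L,U]$ is nonempty. Let $w=U-L$ and $\rho>0$. Consider families $a=(a^{i,s})$ of vectors in the unit ball of $\mathbb R^n$, indexed by $i\le n$ and $s=\pm1$. Define
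$$
\begin{aligned}
b_{i,s}(a)&=\max_{v\in Q}\big(sv_i-\langle a^{i,s},v\rangle\big),\\
\Delta_{i,s}(a,\theta)&=\langle a^{i,s},\theta\rangle+b_{i,s}(a)-s\theta_i+\rho|a^{i,s}|_2,\\
\Phi(a)&=\max_{\theta\in Q}\sum_{i,s}w_i\Delta_{i,s}(a,\theta).
\end{aligned}
$$
Given $a$ and a vector $z\in\mathbb R^n$, update the box by
$$
Z_{i,s}=\langle a^{i,s},z\rangle+b_{i,s}(a)+\tfrac\rho2|a^{i,s}|_2,\qquad U_i'=U_i\wedge Z_{i,1},\qquad L_i'=L_i\vee(-Z_{i,-1}).\tag{2.1}
$$

**Lemma 2.1.** *(i) We have $\min_a\Phi(a)\le|w|_2\sup_{\theta\in Q}|\omega_Q(\theta,\rho)|_2$.*

*(ii) Suppose that $\mu\in Q$ and $|\langle a^{i,s},z-\mu\rangle|\le\frac\rho2|a^{i,s}|_2$ for all $i,s$. Then $\mu\in[L',U']$ and $|U'-L'|_2^2\le\Phi(a)$.*

*Proof.* (i) Fix $\theta\in Q$. By the minimax theorem,
$$
\begin{aligned}
\min_a\Delta_{i,s}(a,\theta)&=\min_{|\alpha|_2\le1}\ \max_{v\in Q,\ |h|_2\le\rho}\big(s(v_i-\theta_i)-\langle\alpha,v-\theta-h\rangle\big)\\
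&=\max_{v\in Q}\big(s(v_i-\theta_i)-(|v-\theta|_2-\rho)_+\big).
\end{aligned}
$$
Moving $v$ towards $\theta$ until it enters $B(\theta,\rho)$ changes $v_i$ by at most $(|v-\theta|_2-\rho)_+$. So the last maximum is the modulus $\omega_i^\pm(\theta,\rho)$ of $Q$ with sign $s$.

The sum that defines $\Phi$ is convex in $a$ and affine in $\theta$, and both domains are compact and convex. A second application of the minimax theorem gives
$$
\min_a\Phi(a)=\max_{\theta\in Q}\langle w,\omega_Q(\theta,\rho)\rangle .
$$
The Cauchy–Schwarz inequality proves (i).

(ii) The assumptions give $s\mu_i\le Z_{i,s}\le s\mu_i+\Delta_{i,s}(a,\mu)$. Thus $\mu\in[L',U']$. Moreover, $U_i'-L_i'$ is at most $w_i$, and at most $\Delta_{i,1}(a,\mu)+\Delta_{i,-1}(a,\mu)$. Multiply these two bounds and sum over $i$. ∎

### 2.2. The estimator

Put
$$
\tau=8\sigma\sqrt{\log(en)},\qquad T=\lceil\log_4n\rceil,\qquad \sigma_t^2=2\cdot4^t\sigma^2\quad(t=0,\dots,T).
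$$
We split the data by adding noise, as in [18]. Since $\sum_t\sigma^2/\sigma_t^2\le1$, the matrix $\operatorname{diag}(\sigma_t^2)-\sigma^2\mathbf 1\mathbf 1^T$ is positive semidefinite. To each $y_i$, add the components of an independent centered Gaussian vector with this covariance. This produces independent vectors $y^{(t)}\sim\mathcal N(\mu,\sigma_t^2I)$, $t=0,\dots,T$.

1. Start from the box with sides $y_i^{(0)}\pm\tau/2$.
2. For $t=T,T-1,\dots,1$, set $\rho=2^t\tau$. Find $a$ with $\Phi(a)\le\min\Phi+\rho|w|_2/8$, and apply (2.1) with $z=y^{(t)}$. If the new box misses $K$, keep the old box and stop.
3. Return the final box $[L,U]$ and a point $\hat\mu\in K\cap[L,U]$.

If the initial box misses $K$, return that box together with the projection $\hat\mu$ of $y^{(0)}$ onto $K$.

For $\mu\in K$, let $K_\mu=\{\theta\in K:|\theta-\mu|_\infty\le\tau\}$.

**Theorem 2.2.** *For every $\mu\in K$ there is an event of probability at least $1-n^{-2}$ on which $\mu\in[L,U]$, and on which*
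$$
|\hat\mu-\mu|_2\le|U-L|_2\le r
$$
*for every $r\ge\tau$ such that*
$$
\sup_{\theta\in K_\mu\cap B(\mu,r)}|\omega_{K_\mu}(\theta,\tau)|_2\le r/8 .\tag{2.2}
$$
*For such $r$, we also have $\mathbb E_\mu|\hat\mu-\mu|_2^2\le Cr^2$. The procedure uses $O(n^3\log n)$ linear maximizations over intersections of $K$ with boxes, and at most one projection.*

*Proof.* Consider the event on which $|y^{(0)}-\mu|_\infty\le\tau/2$ and, in every round that is performed,
$$
|\langle a^{i,s},y^{(t)}-\mu\rangle|\le2^{t-1}\tau|a^{i,s}|_2\qquad\text{for all }i,s.
$$
The family $a$ of round $t$ is independent of $y^{(t)}$. So each of these $n(1+2T)\le2n^2$ conditions fails with probability at most $(en)^{-4}$.

On this event, Lemma 2.1(ii) shows that every box contains $\mu$. In every round, therefore, $Q\subset K_\mu\cap B(\mu,|w|_2)$.

We claim that $|w|_2\le2^tr$ at the start of round $t$. This holds for $t=T$, since then $|w|_2=\tau\sqrt n$. If it holds for $t$, then (1.3) and (2.2) give $|\omega_Q(\theta,2^t\tau)|_2\le2^tr/8$ for all $\theta\in Q$. By Lemma 2.1,
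$$
|U'-L'|_2^2\le2^tr\Big(\frac{2^tr}8+\frac{2^t\tau}8\Big)\le4^{t-1}r^2 .
$$
This proves the claim, and after round $1$ it gives $|U-L|_2\le r$.

In all cases, $|\hat\mu-\mu|_2\le|y^{(0)}-\mu|_2+\tau\sqrt n/2$. By the Cauchy–Schwarz inequality, the complementary event contributes at most $C\tau^2$ to the risk.

It remains to count operations. A value and a subgradient of the convex function $\Phi$ require $2n+1$ linear maximizations over $Q$. The block $(i,s)$ of a subgradient has norm at most $w_i(|w|_2+\rho)\le2\sqrt n\,\rho w_i$. The domain of $\Phi$ has radius $\sqrt{2n}$. After $N$ steps, the projected subgradient method therefore has error at most $4n\rho|w|_2/\sqrt N$. So $O(n^2)$ steps per round suffice. ∎

The worst-case width of this band is optimal up to logarithms, for every $K$ of diameter at least $\sigma$. This follows from the two-point argument of Low [17]. Gaussian laws with means at distance at most $\sigma$ are within $0.39$ in total variation. Hence any band with coverage $0.95$ on $K$ contains both $\theta$ and a given $v\in K\cap B(\theta,\sigma)$ with $\mathbb P_\theta$-probability at least $1/2$. Its expected squared width at $\theta$ is then at least $|\omega(\theta,\sigma)|_2^2/8$.

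For estimation, however, $\omega$ can be far too large. An $\ell_1$-ball of radius $\sigma$ has $|\omega^+(0,\sigma)|_2^2=n\sigma^2$, while its minimax risk is at most $\sigma^2$. The next section shows that this cannot happen in convex regression.

## 3. Lower bounds from local moduli

### 3.1. Sets that are closed under maxima

The following bound is stated for a general experiment, so that it also applies to random designs.

**Proposition 3.1.** *Let $K$ be closed, convex and stable under $\vee$. Let $(\mathbb Q_u)_{u\in K}$ be probability measures with $\mathrm{KL}(\mathbb Q_u,\mathbb Q_v)\le1$ whenever $|u-v|_2\le\rho$. Let $p=\lfloor\log_2n\rfloor+1$. Then for every $\theta\in K$ and every estimator $\tilde u$,*
$$
\sup_{u\in K}\mathbb E_{\mathbb Q_u}|\tilde u-u|_2^2\ge\frac{|\omega^+(\theta,\rho)|_2^2}{60p^2}.
$$
*In particular, $\Gamma(K)\le60p^2\,\mathfrak R(K)$.*

*Proof.* For $i\le n$, choose $g^i\in K\cap B(\theta,\rho)$ with $g^i_i=\theta_i+\omega_i^+(\theta,\rho)$. Replacing $g^i$ by $g^i\vee\theta$, we may assume that $g^i\ge\theta$. For $n<i\le2^p$, put $g^i=\theta$. For $S\subset\{1,\dots,2^p\}$, let
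$$
F(S)=\theta\vee\bigvee_{i\in S}g^i\in K .
$$
Adding one index to $S$ changes $F(S)$ by at most $\rho$ in Euclidean norm.

Fix $m\in\{1,2,4,\dots,2^{p-1}\}$. Consider the prior given by $F(S)$, where $S$ contains each index independently with probability $1/(2m)$.

Fix a coordinate $j$, and rank the indices $i$ by decreasing value of $g^i_j-\theta_j$. Denote the ordered values by $t_{j,1}\ge t_{j,2}\ge\cdots$. Then $t_{j,1}\ge\omega_j^+(\theta,\rho)$ and $t_{j,2^p}=0$. Consider two disjoint events:

- $A_0$: the set $S$ contains no index of rank less than $2m$;
- $A_1$: it contains exactly one such index, and that index has rank at most $m$.

Both have probability at least $1/(2e)$. A set drawn conditionally on $A_1$ can be obtained from a set drawn conditionally on $A_0$, by adding a uniform index of rank at most $m$. This addition raises $F_j$ by at least $t_{j,m}-t_{j,2m}$.

Apply (1.4) to each such pair of sets and average. The Bayes risk in coordinate $j$ is at least $(t_{j,m}-t_{j,2m})^2/(8e^2)$.

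Now sum over $j$ and average over the $p$ values of $m$. Since $8e^2<60$, the maximal risk is at least
$$
\frac1{60p}\sum_j\sum_m(t_{j,m}-t_{j,2m})^2\ge\frac1{60p^2}\sum_jt_{j,1}^2 .\qquad∎
$$

### 3.2. From lower moduli to upper moduli

Theorem 2.2 also involves $\omega^-$, and convex functions are not stable under minima. We use Helly's theorem instead.

Let $\mathcal C\subset\mathbb R^n$ be nonempty, closed, convex, and stable under $\vee$ and under subtraction of positive constants. For every $u\in\mathbb R^n$, it has a largest element below $u$, which we denote by $\operatorname{env}(u)$. We say that $\mathcal C$ has *order $\kappa\ge1$* if, for every $u$ and $j$, there is a set $J$ of at most $\kappa$ coordinates such that
$$
v\in\mathcal C\ \text{ and }\ v\le u\text{ on }J\quad\Longrightarrow\quad v_j\le\operatorname{env}(u)_j .\tag{3.1}
$$
A *model of order $\kappa$* is a nonempty intersection of such a set with a closed box, whose sides may be infinite.

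**Lemma 3.2.** *Let $\mathcal A$ be a nonempty convex set of affine functions on $\mathbb R^d$, stable under subtraction of positive constants. Let $\mathcal C(\mathcal A)$ be the closure of the set of vectors $(\max_{m\le k}\ell_m(x_i))_{i\le n}$, with $k\ge1$ and $\ell_1,\dots,\ell_k\in\mathcal A$. Then $\mathcal C(\mathcal A)$ has order $d+2$.*

*Proof.* A convex combination of two finite maxima is the maximum of the combinations of their pieces. So $\mathcal C(\mathcal A)$ is convex, and the stability properties are clear.

Let $t=\operatorname{env}(u)_j$. The convex sets
$$
\{\ell\in\mathcal A:\ \ell(x_j)>t,\ \ell(x_i)\le u_i\},\qquad i=1,\dots,n,
$$
lie in a space of dimension $d+1$ and have no common point. By Helly's theorem, this remains true for some set $J$ of at most $d+2$ indices.

Suppose that $v$ violates (3.1). Approximate $v$ within $\delta$ by a finite maximum, take a piece that is active at $x_j$, and subtract $\delta$ from it. For small $\delta$ this gives a common point of the sets indexed by $J$, a contradiction. ∎

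Thus $\mathcal K$ and $\mathcal K(V)$ are models of order $d+2$. So are their Lipschitz and coordinatewise monotone versions, which are obtained by restricting the slopes in $\mathcal A$.

**Proposition 3.3.** *Let $K$ be a model of order $\kappa$, and let $\varepsilon=1/(2\kappa H_n)$. For all $\theta\in K$ and $\rho>0$,*
$$
|\omega(\theta,\rho)|_2\le10\kappa^2H_n^{5/2}\,G,\qquad\text{where}\quad G=\sup_{u\in K}|\omega^+(u,\varepsilon\rho)|_2 .
$$

The proof lowers $\theta$ at a random set of coordinates, and shows that the result can be raised again at small cost. Its last step is the backwards analysis of randomized geometric algorithms [5, 22].

*Proof.* By (1.3), $|\omega^+(\theta,\rho)|_2\le G/\varepsilon$. It is enough to show that $|\omega^-(\theta,\rho)|_2\le8\kappa^2H_n^{5/2}G$, and we may assume that $\omega^-(\theta,\rho)\ne0$.

Let $h_1\ge\dots\ge h_n$ be the ordered entries of $\omega^-(\theta,\rho)$. Since $\sum_kh_k^2\le H_n\max_kkh_k^2$, there are $h>0$ and a set $W$ such that
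$$
\omega_i^-(\theta,\rho)\ge h\quad(i\in W),\qquad |W|h^2\ge|\omega^-(\theta,\rho)|_2^2/H_n .\tag{3.2}
$$
For $i\in W$, choose $g^i\in K\cap B(\theta,\rho)$ with $g^i_i\le\theta_i-h$. Let $\bar\theta=\theta\vee\bigvee_{i\in W}g^i\in K$. Then
$$
0\le\bar\theta-\theta\le\omega^+(\theta,\rho),\qquad g^i\le\bar\theta-he_i .
$$
Write $K$ as the intersection of $\mathcal C$ with a box, and put $\eta=\varepsilon h$. For $i\in S\subset W$, define
$$
F(S)=\operatorname{env}(\bar\theta-\eta\mathbf 1_S),\qquad I_{ij}(S)=F_j(S\setminus\{i\})-F_j(S)\ge0 .
$$

*Step 1: $F(S)\in K$, and for each $j$ at most $\kappa$ of the numbers $I_{ij}(S)$ are nonzero.*

Let $J$ be given by (3.1) for $u=\bar\theta-\eta\mathbf 1_S$ and the coordinate $j$. The vector
$$
v=\bar\theta+\varepsilon\sum_{i\in S\cap J}(g^i-\bar\theta)
$$
is a convex combination of points of $K$, and $v\le u$ on $J$. Hence $v_j\le F_j(S)\le\bar\theta_j$. So $F_j(S)$ satisfies the box constraint, and $F(S)\in K$.

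If $i\notin J$, then $F(S\setminus\{i\})\le u$ on $J$. By (3.1), $I_{ij}(S)=0$.

*Step 2: for $i\in S$ and all $j$,*
$$
I_{ij}(S)\le\omega_j^+(F(S),\varepsilon\rho)+\omega_j^+(\theta,\varepsilon\rho)+\varepsilon\eta .\tag{3.3}
$$
Consider the following two elements of $\mathcal C$:
$$
v'=(1-\varepsilon)F(S\setminus\{i\})+\varepsilon g^i-\varepsilon\eta\mathbf 1,\qquad v=(1-\varepsilon)F(S\setminus\{i\})+\varepsilon\theta-\varepsilon\eta\mathbf 1 .
$$
We have
$$
v'\le\bar\theta-(1-\varepsilon)\eta\mathbf 1_{S\setminus\{i\}}-\eta e_i-\varepsilon\eta\mathbf 1\le\bar\theta-\eta\mathbf 1_S .
$$
Therefore $v'\le F(S)$, which gives $v-F(S)\le\varepsilon(\theta-g^i)$.

The vector $v\vee F(S)$ lies between $F(S)$ and $\bar\theta$, so it belongs to $K$. By the last inequality, it is within $\varepsilon\rho$ of $F(S)$. Consequently,
$$
\omega_j^+(F(S),\varepsilon\rho)\ge v_j-F_j(S)\ge I_{ij}(S)-\varepsilon(\bar\theta_j-\theta_j)-\varepsilon\eta .
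$$
Since $\varepsilon(\bar\theta_j-\theta_j)\le\varepsilon\omega_j^+(\theta,\rho)\le\omega_j^+(\theta,\varepsilon\rho)$, this proves (3.3).

*Step 3: averaging.* Order $W$ uniformly at random, and let $S_k$ consist of the first $k$ elements. For $j\in W$, we have $F_j(\emptyset)=\bar\theta_j$ and $F_j(W)\le\bar\theta_j-\eta$. Given $S_k$, the element added last is uniform on $S_k$. By Steps 1 and 2,
$$
\eta\le\sum_{k=1}^{|W|}\frac1k\,\mathbb E\sum_{i\in S_k}I_{ij}(S_k)\le\kappa\sum_{k=1}^{|W|}\frac1k\Big(\mathbb E\,\omega_j^+(F(S_k),\varepsilon\rho)+\omega_j^+(\theta,\varepsilon\rho)+\varepsilon\eta\Big).
$$
The terms $\varepsilon\eta$ contribute at most $\eta/2$. Subtract them and take Euclidean norms over $j\in W$. This yields $\eta\sqrt{|W|}/2\le2\kappa H_nG$, that is, $h\sqrt{|W|}\le8\kappa^2H_n^2G$. Together with (3.2), this completes the proof. ∎

## 4. Convex regression and arbitrary design points

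### 4.1. Local and global minimaxity

We have $\tau/(2\kappa H_n)\le8\sigma$. Hence (1.3) and Propositions 3.1 and 3.3 show that every model $Q$ of order $\kappa$ satisfies
$$
\sup_{\theta\in Q}|\omega_Q(\theta,\tau)|_2^2\le\frac{\Lambda}{128}\,\mathfrak R(Q),\qquad \Lambda=C_0\kappa^4\log^7(en),\tag{4.1}
$$
where $C_0$ is an absolute constant.

**Theorem 4.1.** *Let $K$ be a model of order $\kappa$, and apply the procedure of Section 2 to $K$.*

*(i) Let $\mu\in K$ and $r\ge\tau$ satisfy $\mathfrak R(K_\mu\cap B(\mu,2r))\le r^2/\Lambda$. Then $\mathbb E_\mu|\hat\mu-\mu|_2^2\le Cr^2$. Moreover, with probability at least $1-n^{-2}$, the band contains $\mu$ and $|U-L|_2\le r$.*

*(ii) We have $\sup_{\mu\in K}\mathbb E_\mu|\hat\mu-\mu|_2^2\le C\Lambda\,\mathfrak R(K)$.*

*Proof.* (i) We verify (2.2). If it fails, some $\theta\in K_\mu\cap B(\mu,r)$ has $|\omega_{K_\mu}(\theta,\tau)|_2>r/8$. By continuity, there is $\rho<\tau$ with $|\omega_{K_\mu}(\theta,\rho)|_2=r/8$. With moduli computed in $K_\mu$, let
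$$
Q=K_\mu\cap[\theta-\omega^-(\theta,\rho),\ \theta+\omega^+(\theta,\rho)] .
$$
This is a model of order $\kappa$, and it is contained in $B(\mu,2r)$. It contains $K_\mu\cap B(\theta,\rho)$, so $|\omega_Q(\theta,\tau)|_2\ge r/8$. Then (4.1) gives $r^2/64\le r^2/128$, a contradiction.

(ii) If $\operatorname{diam}K\ge\sigma$, then $\mathfrak R(K)\ge c\sigma^2$, and we apply (i) with $r^2=\max(\tau^2,\Lambda\mathfrak R(K))$. Otherwise the loss is at most $(\operatorname{diam}K)^2\le C\mathfrak R(K)$. ∎

Part (i) is a local minimax statement. Let $r(\mu)$ be the infimum of the radii $r$ allowed there. The risk at $\mu$ is at most $Cr(\mu)^2$. If $r(\mu)\ge2\tau$, the radius $r(\mu)/2$ is not allowed, so
$$
\mathfrak R\big(K\cap B(\mu,r(\mu))\big)\ge r(\mu)^2/(4\Lambda).
$$
Thus no estimator is substantially better throughout that ball, even if it is told the ball in advance.

*Proof of Theorem 1.1(ii).* Take $K=\mathcal K$. This is the projection onto $\theta$ of the polyhedron
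$$
\{(\theta,s_1,\dots,s_n):\ \theta_j\ge\theta_i+\langle s_i,x_j-x_i\rangle\text{ for all }i,j\},
$$
which gives the computational claim.

For $\mu\in\mathcal K(V)$, we have $K_\mu\subset\lambda\mathcal K(V)-\tau\mathbf 1$, where $\lambda=1+2\tau/V\le17\sqrt{\log(en)}$. Rescaling the data and adding noise shows that $\mathfrak R(K_\mu)\le\lambda^2\mathfrak R(\mathcal K(V))$. Also, $\mathfrak R(\mathcal K(V))\ge c\sigma^2$. Apply Theorem 4.1(i) with $r^2=\max(\tau^2,\Lambda\lambda^2\mathfrak R(\mathcal K(V)))$. ∎

### 4.2. The minimax risk and piecewise affine oracles

Maxima of affine functions were used as sieves in [1, 12]. Theorem 1.1(i) shows that their oracle risk has the right order for every design. In particular, for $d=1$ the worst case of the bound (1.1) is always minimax up to logarithms. The approximation step below samples in proportion to squared residuals, an idea familiar from low-rank approximation [7].

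*Proof of Theorem 1.1(i).* Write $\Gamma=\Gamma(\mathcal K(V))$. The first inequality is Proposition 3.1.

For the second, fix $q\le n$. The coefficients of $\ell_1,\dots,\ell_q$ form a vector of $\mathbb R^{q(d+1)}$. The at most $n^3$ linear forms $\ell_m(x_i)-\ell_{m'}(x_i)$ have at most $(2n^3+1)^{q(d+1)}$ sign patterns. On each pattern, the vector $(\max_m\ell_m(x_i))_i$ is a linear function of the coefficients. So $\{u:q(u)\le q\}$ is covered by that many subspaces of dimension at most $q(d+1)$. Apply (1.5) with the weights $q+q(d+1)\log(2n^3+1)$.

For the third, note that $\Gamma\ge\sigma^2$, because the constant $\sigma/\sqrt n$ is admissible in (1.2) at $\theta=0$. Fix $\mu\in\mathcal K(V)$. For each $i$, choose an affine function $\ell_i$ with $\ell_i(x_i)=\mu_i$ and $\ell_i\le\mu$ on the design. Let $k=\lceil64\Gamma/\sigma^2\rceil$.

Suppose that $u\in\mathcal K(V)$ satisfies $u\le\mu$, and that $w=\mu-u$ has $|w|_2^2\ge8\Gamma$. Draw $k$ independent indices with probabilities $\pi_i=w_i^2/|w|_2^2$. Let $u'$ be the maximum of $u$ and the corresponding functions $\ell_i$. Put
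$$
E_i=\sum_j(\ell_i(x_j)-u_j')_+^2 .
$$
By exchangeability, one further draw exceeds all $k$ previous ones at $x_j$ with probability at most $1/(k+1)$. Its excess over $u'_j$ is at most $w_j$. So there is a realization with $\sum_i\pi_iE_i\le|w|_2^2/k$.

Let $\rho^2=8|w|_2^2/k$. By Markov's inequality, the indices with $E_i>\rho^2$ contribute at most $|w|_2^2/8$ to $|\mu-u'|_2^2$. Every other index satisfies $\mu_i-u_i'\le\omega_i^+(u',\rho)$. By (1.3),
$$
|\mu-u'|_2^2\le\frac{|w|_2^2}8+\max\Big(1,\frac{\rho^2}{\sigma^2}\Big)\Gamma\le\frac{|w|_2^2}4 .
$$
Start from $u=0$ and repeat this step. After at most $C\log(enV/\sigma)$ steps, we reach a vector $u$ with $|\mu-u|_2^2\le8\Gamma$ and $\sigma^2q(u)\le C\log(enV/\sigma)\Gamma$. ∎

### 4.3. Worst-case product grids and the rate $n^{-1/d}$

A product grid is a design $A_1\times\dots\times A_d$, where each $A_l\subset\mathbb R$ has $m\ge2$ points, so that $n=m^d$. The following is the multivariate counterpart of the worst-case rate found in [2].

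**Corollary 4.2.** *Let $d\ge2$. There are constants $c_d,C_d>0$, depending only on $d$, such that*
$$
c_d\,\sigma^2n^{-1/d}\le\sup_{\text{product grids}}\frac{\mathfrak R(\mathcal K(\sigma))}n\le C_d\,\sigma^2n^{-1/d}\log^3(en).
$$

The proof, in Appendix A, evaluates the caps (1.2). Equispaced grids have the faster rate $n^{-4/(d+4)}$, up to logarithms [15].

## 5. Random design

Let $\mathcal X\subset\mathbb R^d$ be a convex body, and let $\mathcal F$ be the class of convex functions from $\mathcal X$ to $[0,1]$. We observe $Y_i=f(X_i)+\xi_i$ with $f\in\mathcal F$. The points $X_1,\dots,X_n$ are independent with law $P$, and independent of $\xi$. Let $\mathfrak R_P$ be the minimax risk over $\mathcal F$ for the loss $\|\tilde f-f\|_P^2=\int(\tilde f-f)^2dP$, among estimators that may depend on $P$.

Let $\mathcal A$ be the set of affine functions that are at most $1$ on $\mathcal X$. For a design $Z=(z_1,\dots,z_N)$ in the interior of $\mathcal X$, let $K(Z)=\mathcal C(\mathcal A)\cap[0,1]^N$. This model of order $d+2$ is exactly the set of value vectors of $\mathcal F$. Indeed, each $f\in\mathcal F$ has supporting functions in $\mathcal A$, and each $u\in K(Z)$ is interpolated by
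$$
f_u(x)=0\vee\sup\{\ell(x):\ \ell\in\mathcal A,\ \ell(z_i)\le u_i\text{ for all }i\}\in\mathcal F .
$$
Apply Section 2 to $K(X_1,\dots,X_n)$, and put $\hat f=f_{\hat\mu}$. This estimator does not use $P$. Its linear maximizations are convex programs involving the support function of $\mathcal X$.

**Theorem 5.1.** *Suppose that $P$ has a density bounded by $\beta$ with respect to the uniform distribution on $\mathcal X$. Then*
$$
\sup_{f\in\mathcal F}\mathbb E\|\hat f-f\|_P^2\le C_{d,\sigma}\log^{16}(en\beta)\ \mathfrak R_P ,
$$
*where $C_{d,\sigma}$ depends only on $d$ and $\sigma$.*

No lower bound on the density is needed, the boundary of $\mathcal X$ is arbitrary, and $\beta$ may grow polynomially with $n$. The proof is in Appendix B.

We have not optimized the powers of $d$ and $\log n$ in this paper, and we do not know whether the logarithms can be removed. Unlike the oracle inequalities of [2], our upper bounds assume a well-specified model. Unlike [16], they assume Gaussian noise.

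## Appendix A. Proof of Corollary 4.2

*Upper bound.* Fix $\theta\in\mathcal K(\sigma)$ and $0<h\le\sigma$. We count the points $x_i$ with $\omega_i^+(\theta,\sigma)\ge h$.

For such a point, take $\ell$ as in (1.2). Consider the two-dimensional slice of the grid through $x_i$ in which only the first two coordinates vary. On one of the four closed quadrants of this slice at $x_i$, we have $\ell\ge\theta_i+h$. That quadrant contains at most $M=4\sigma^2/h^2$ points $x_j$ with $\theta_j\le\theta_i+h/2$.

Classify the points by their slice, their quadrant and the integer $\lfloor2\theta_i/h\rfloor$. There are at most $12m^{d-2}\sigma/h$ classes. Each point of a class has at most $M$ points of the same class in its quadrant.

Fix a class, and cut the index grid of its slice into squares of side $b=\lceil2\sigma/h\rceil$. Group the squares into diagonals that run in the direction of the quadrant. On each diagonal, the first occupied square holds at most $b^2$ points of the class. The later squares lie in the quadrant of any of these points, so together they hold at most $M\le b^2$.

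If $b\le m$, there are at most $3m/b$ diagonals, and the class has at most $6mb$ points. If $b>m$, this bound is trivial. Hence
$$
\#\{i:\omega_i^+(\theta,\sigma)\ge h\}\le C\sigma^2m^{d-1}/h^2 .
$$
All moduli are at most $\sigma$, so the $k$-th largest squared modulus is at most $C\sigma^2m^{d-1}/k$. Thus $\Gamma(\mathcal K(\sigma))\le C\sigma^2m^{d-1}H_n$, and Theorem 1.1(i) applies.

*Lower bound.* Take the points $x_i=((2d)^{i_1},\dots,(2d)^{i_d})$ for $i\in\{1,\dots,m\}^d$. Write $|i|=\sum_l i_l$, and define
$$
\ell_i(x)=\sigma\Big(1-\frac1{2d}\sum_{l=1}^d(2d)^{-i_l}x^{(l)}\Big),
$$
where $x^{(l)}$ is the $l$-th coordinate of $x$. Then $\ell_i\le\sigma$ on the design and $\ell_i(x_i)=\sigma/2$. If $j\ne i$ and $|j|\ge|i|$, then $j_l>i_l$ for some $l$, and so $\ell_i(x_j)\le0$.

Choose $s$ such that $W=\{i:|i|=s\}$ has at least $m^{d-1}/d$ elements. Let $\theta=0\vee\max_{|i|<s}\ell_i$ on the design. Then $\theta_j\ge\sigma/2$ for $|j|<s$, and $\theta_j=0$ otherwise. For $t\in[0,1/2]^W$,
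$$
\theta\vee\max_{i\in W}t_i\ell_i=\theta+\frac\sigma2\sum_{i\in W}t_ie_i .
$$
So $\mathcal K(\sigma)$ contains a cube of dimension $|W|$ and side $\sigma/4$. Applying (1.4) in each coordinate under the uniform prior on its vertices gives $\mathfrak R(\mathcal K(\sigma))\ge c\sigma^2|W|$. ∎

## Appendix B. Proof of Theorem 5.1

Here constants may depend on $d$ and $\sigma$. Put $\mathsf L=\log(en\beta)$ and $\delta=\min(1,\sigma^2)/n$. Comparing two constant functions gives $\mathfrak R_P\ge c/n$. We write $\|\cdot\|_n$ and $\|\cdot\|_N$ for the empirical $L_2$ norms on the first $n$ and $N$ points.

*Step 1: a large auxiliary design.* Gao and Wellner [10] proved that the bounded convex functions on a convex body in the unit ball have $L_2$ bracketing entropy at most $C\epsilon^{-d}$, for $0<\epsilon<1$. After an affine change of variables, it follows that $\mathcal F$ has $L_2(P)$ bracketing entropy at most $C(\sqrt\beta/\epsilon)^d$.

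Extend the sample to independent points $Z=(X_1,\dots,X_N)$ with law $P$. Use brackets of size $\delta/20$, Hoeffding's inequality and a union bound. For some $N\ge n$ with $\log N\le C\mathsf L$, this gives
$$
\sup_{f,g\in\mathcal F}\big|\|f-g\|_P^2-\|f-g\|_N^2\big|\le\delta\tag{B.1}
$$
with probability at least $1-1/n$. The complementary event contributes at most $1/n$ to the risk.

From now on, condition on the unordered set $Z$ and assume (B.1). Then $X_1,\dots,X_n$ is a uniform sample without replacement from $Z$.

*Step 2: the moduli of $K(Z)$.* Let $\rho=\sigma\sqrt{N/n}$. For $u\in K(Z)$, let $\mathbb Q_u$ be the law of a fresh sample of size $n$ with regression function $f_u$. If $|u-v|_2\le\rho$, then (B.1) gives
$$
\mathrm{KL}(\mathbb Q_u,\mathbb Q_v)=\frac{n}{2\sigma^2}\|f_u-f_v\|_P^2\le1 .
$$
Projecting a nearly minimax estimator onto a fine net of $\mathcal F$ gives an $\mathcal F$-valued estimator with risk at most $5\mathfrak R_P$. By (B.1), its values on $Z$ estimate $u$ with risk at most $CN\mathfrak R_P$.

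Propositions 3.1 and 3.3 now show the following. With $\epsilon^2=C\mathsf L^7\mathfrak R_P$ and $r=\epsilon\sqrt N$, we have $r\ge\rho$ and
$$
\sup_{\theta\in K(Z)}|\omega(\theta,\rho)|_2\le r/8 .
$$

*Step 3: covering by boxes.* We claim that $K(Z)$ is covered by at most $e^D$ boxes $[l^m,u^m]\subset[0,1]^N$ of diameter at most $r$, where $D\le C\mathsf L^2n\epsilon^2$.

We use the dual Sudakov inequality [21]. For a seminorm $\nu$ and a standard Gaussian vector $g$, it states that a Euclidean ball of radius $R$ is covered by $\exp(CR^2(\mathbb E\nu(g))^2/s^2)$ balls of $\nu$-radius $s$.

Take a box of diameter at most $2^tr$, with $t\ge1$, whose intersection $Q$ with $K(Z)$ is nonempty. Let $a$ minimize $\Phi$ at the scale $2^t\rho$. Let $\nu(v)=\max|\langle a^{i,s},v\rangle|/|a^{i,s}|_2$, where the maximum runs over the nonzero vectors $a^{i,s}$. Then $\mathbb E\nu(g)\le C\sqrt{\log N}$. So $Q$ is covered by $\exp(C\mathsf Lr^2/\rho^2)$ balls of $\nu$-radius $2^{t-1}\rho$.

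For each ball that meets $Q$, use its center as $z$ in (2.1). By Lemma 2.1 and (1.3), the resulting boxes cover $Q$ and have diameter at most $2^{t-1}r$. Starting from $[0,1]^N$, at most $C\mathsf L$ such rounds are needed. This proves the claim.

*Step 4: the observed design.* Bernstein's inequality holds for sampling without replacement [13]. With a union bound, it yields a random variable $\zeta\ge0$ with $\mathbb E\zeta\le C(D+1)/n$ such that, for all $m,m'$,
$$
\|u^m-l^m\|_n^2\le2\epsilon^2+\zeta,\qquad\|l^m-l^{m'}\|_N^2\le2\|l^m-l^{m'}\|_n^2+\zeta .
$$
By the first inequality, the vectors $l^m$ restricted to the observed points form a net of $K(X_1,\dots,X_n)$. Applying (1.5) to the lines that they span gives
$$
\mathfrak R(K(X_1,\dots,X_n))/n\le C\big(\epsilon^2+\zeta+(D+1)/n\big).
$$
The two inequalities, the triangle inequality and (B.1) also give
$$
\|f-g\|_P^2\le C\big(\|f-g\|_n^2+\epsilon^2+\zeta\big)\qquad\text{for all }f,g\in\mathcal F .
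$$
Apply Theorem 4.1(ii) conditionally on the design, and take expectations. The risk of $\hat f$ is at most
$$
C\mathsf L^7\big(\epsilon^2+(D+1)/n\big)\le C\mathsf L^{16}\mathfrak R_P .\qquad∎
$$
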